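\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\qed}{\nopagebreak\hspace*{\fill}\rule{1ex}{1.4ex}\medskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{{\rm(\roman{enumi})}}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\F}{{\cal F}}
\newcommand{\G}{{\cal G}}
\newcommand{\Ri}{{\cal R}}
\newcommand{\Ti}{{\cal T}}
\newcommand{\eps}{\epsilon}
\newcommand{\Zev}{\Z^2_{\rm even}}
\newcommand{\Arm}{{\rm Arm}}

\begin{document}

\title{Black Noise and Exceptional Times for Critical Oriented Percolation in Dimension $1+1$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Critical oriented percolation on $\Zev$ has no infinite open path. We prove that if the edges are resampled independently at rate one, then almost surely there are exceptional times at which an infinite open path appears, and that these times form a set of Hausdorff dimension at least $1/2$. We also prove that every subsequential scaling limit of the critical model is a stochastic flow of closed relations on $\R$ which generates a black noise. This partly answers a question of Sarkar and Sun. The main step is to push the right edge back by a macroscopic distance by closing a bounded number of edges taken from a sparse random set. The proofs use no exact exponents, planar self-duality or four-arm estimates.
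\end{abstract}

\section{Introduction}
\subsection{Model and Description of Main Results}

Each site $(x,k)$ of $\Zev:=\{(x,k)\in\Z^2: x+k \mbox{ is even}\}$ has two outgoing edges, which end at $(x\pm1,k+1)$. We call $x$ space and $k$ time. Edges are open ($\omega_e=1$) independently with probability $p$, and $z\to z'$ means that an oriented path of open edges joins $z$ to $z'$. Throughout the paper $p$ equals the critical value $p_c\in(0,1)$, at which there is a.s.\ no infinite open path \cite{BG90}. With $o:=(0,0)$, the survival probability and the \emph{right edge} started at $z=(x,k)$ are
$$
\pi(n):=\P(o\to\Z\times\{n\}),\qquad r_z(n):=\max\{y: (-\infty,x]\times\{k\}\to(y,n)\}.
$$

For $p>p_c$, Sarkar and Sun \cite{SS13} showed that the right edges, and the rightmost infinite open paths, converge to the Brownian web. They asked what structures appear in the scaling limit at or near $p_c$, where they had neither an existence result nor a conjectural description.

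The Brownian web is a black noise \cite{T04}: the randomness of disjoint time intervals is independent and determines the whole, yet no observable is a sum of infinitesimal contributions. Its discrete version has exceptional times when it is resampled dynamically \cite{FNRS09}. Critical unoriented planar percolation has both properties \cite{SSm11,SSt10,GPS10}. We prove that critical oriented percolation has them too.

The mechanism is as follows. Let $w_n$ be the width of a critical cluster of height $n$. When the right edge gets close enough to the set of sites that lead to a distant target, a single edge at its tip decides whether the target is reached. There are about $n/w_n$ such moments, and their number has a tractable second moment. We use them to show that resampling a fraction of the edges much larger than $w_n/n$ erases all memory at scale $n$. A separate argument gives $w_n/n\le C\pi(n)^2$. So the configuration forgets its past much faster than survival becomes unlikely, and this produces exceptional times.

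We first recall the box-crossing property and the notion of black noise. We then state the results, give the criterion through which decorrelation is proved, and discuss related work.

\subsection{Box Crossings and Black Noise: Definitions}

A \emph{vertical crossing} of a box is an open path in it from its bottom to its top. A \emph{horizontal crossing} is an open path in it from one lateral side to the other. Let $V(w,n)$ be the probability that $[0,w]\times[0,n]$ is crossed vertically, and $H(w,n)$ the probability that it is crossed from left to right. Our main input is the following result of Duminil-Copin, Tassion and Teixeira \cite[Theorem 1.3]{DTT18}.

\begin{theorem}\label{T:box}{\bf [Box-crossing property]}
There are positive integers $(w_n)$ and $c>0$ such that, for all large $n$,
$$
c\le H(3w_n,n)\le H(w_n,3n)\le 1-c,\qquad c\le V(w_n,3n)\le V(3w_n,n)\le 1-c .
$$
\end{theorem}
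We put $w_n:=1$ for the remaining small $n$, including $n=1$. We rescale space by $w_n$ and time by $n$, and record the connections between times $s<t$ in the closed set
$$
\Ri^n_{s,t}:=\big\{(x/w_n,\,y/w_n): (x,\lfloor sn\rfloor)\to(y,\lfloor tn\rfloor)\big\}\subset\R^2 .
$$
Closed subsets of $\R^2$ form a compact metrizable space under the Fell topology. We regard them as relations, and write $\Ri\circ\Ri'$ for the set of $(x,z)$ such that $(x,y)\in\Ri$ and $(y,z)\in\Ri'$ for some $y$.

Following Tsirelson \cite{T04}, a \emph{noise} is a family of $\sigma$-fields $(\F_{s,t})_{s<t}$ which generates the probability space and is covariant under a measure-preserving time shift, such that for $s<t<t'$ the $\sigma$-fields $\F_{s,t}$ and $\F_{t,t'}$ are independent and together generate $\F_{s,t'}$. Its \emph{first chaos} consists of the centered $g\in L^2$ that satisfy $g=\sum_i\E[g\,|\,\F_{t_{i-1},t_i}]$ for every finite partition $-\infty=t_0<\dots<t_m=\infty$. A nontrivial noise is \emph{black} if its first chaos is $\{0\}$. By contrast, white noise and Poisson noise are generated by their first chaos.

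\subsection{Formulation of Main Results}

Let $(\omega^\tau)_{\tau\ge0}$ be the stationary process in which each edge is resampled at the points of its own rate one Poisson process. The parameter $\tau$ is unrelated to the time coordinate of the lattice. Let $\Ti$ be the set of $\tau$ such that $\omega^\tau$ contains an infinite open path. It has Lebesgue measure zero.

\begin{theorem}\label{T:exc}{\bf [Exceptional times]}
Almost surely $\Ti$ is nonempty, and its Hausdorff dimension lies in $[1/2,\,1-\kappa]$ for some constant $\kappa>0$.
\end{theorem}

This follows from the second part of the next theorem.

\begin{theorem}\label{T:dec}{\bf [Decorrelation]}
There are $\kappa,C>0$ such that the following hold for $0<\tau\le1$ and all large $n$.
\begin{enumerate}
\item Let $f$ be the indicator of a vertical or left-to-right crossing of a box with width in $[w_n/K,Kw_n]$ and height in $[n/K,Kn]$. Then
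$$
{\rm Cov}\big(f(\omega^0),f(\omega^\tau)\big)\le C_K\Big(\frac{w_n}{n\tau}\Big)^{\kappa}.
$$
\item $\P\big(o\to\Z\times\{n\}\mbox{ in both }\omega^0\mbox{ and }\omega^\tau\big)\le C\,\tau^{-1/2}\,\pi(n)^2$.
\end{enumerate}
\end{theorem}

Our last result describes the critical scaling limits.

\begin{theorem}\label{T:black}{\bf [Scaling limits are black noises]}
Every sequence $n\to\infty$ has a subsequence along which the finite-dimensional distributions of $(\Ri^n_{s,t})_{s<t}$ converge. Every limit $(\Ri_{s,t})_{s<t}$ is continuous in probability, is invariant in law under translations of space and time, and has the following properties.
\begin{enumerate}
\item The relations of non-overlapping time intervals are independent, and for each $s<t<t'$, almost surely $\Ri_{s,t'}=\Ri_{s,t}\circ\Ri_{t,t'}$.
\item The $\sigma$-fields $\F_{s,t}:=\sigma(\Ri_{s',t'}: s\le s'<t'\le t)$ form a black noise.
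\end{enumerate}
\end{theorem}
By (i), the images of a closed set under $\Ri_{0,t}$, $t>0$, form a Markov process, which is a continuum analogue of the critical contact process.

\subsection{Decorrelation: A Criterion}

Let $(U_e)$ be i.i.d.\ uniform variables on $[0,1]$, independent of $\omega$. For $0<u\le1$ put
$$
W_u:=\{e:U_e\le u\},\qquad \G_u:=\sigma\big(U,\ (\omega_e)_{e\notin W_u}\big),\qquad Q_f(u):=\E\big[\E[f\,|\,\G_u]^2\big].
$$
Given $\G_u$, the edges of $W_u$ are i.i.d.\ and the other edges are frozen. If $u=1-e^{-\tau}$, then $Q_f(u)=\E[f(\omega^0)f(\omega^\tau)]$. We write $Q_A$ when $f=1_A$. Let $\chi_e:=(\omega_e-p)/\sqrt{p(1-p)}$.

\begin{proposition}\label{P:crit}{\bf [Decorrelation criterion]}
Let $f$ be a $\{0,1\}$-valued function of finitely many edges, and put $a_e:=\E[f\chi_e\,|\,\G_u]$.
\begin{enumerate}
\item $Q_f$ is nonincreasing, $Q_f(1)=\E[f]^2$, and $-uQ_f'(u)=\E\big[\sum_{e\in W_u}a_e^2\big]$.
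\item Let ${\cal E}$ be a finite set of edges and $(R_e)_{e\in{\cal E}}$ events such that $R_e$ occurs whenever $e$ is pivotal for $f$. Assume that each $R_e$ depends only on edges earlier in time than $e$, or that each $R_e$ depends only on edges later than $e$. Let $G\supset\{f=1\}$ be an event which depends neither on ${\cal E}$ nor on the edges that determine the $R_e$. Then
$$
\sum_{e\in{\cal E}\cap W_u}a_e^2\ \le\ \P(G\,|\,\G_u)^2\ \max_{e\in{\cal E}}\P(R_e\,|\,\G_u).
$$
\end{enumerate}
\end{proposition}
{\bf Proof.} Expand $f=\sum_S\hat f(S)\prod_{e\in S}\chi_e$. Then $Q_f(u)=\sum_S\hat f(S)^2(1-u)^{|S|}$, while
$$
\E\Big[\sum_{e\in W_u}a_e^2\Big]=\sum_S\hat f(S)^2\,\P(|S\cap W_u|=1)=\sum_S\hat f(S)^2\,|S|\,u(1-u)^{|S|-1}.
$$
This gives (i). For (ii), work conditionally on $\G_u$, with all sums over ${\cal E}\cap W_u$, and put $g:=\sum a_e\chi_e1_{R_e}$. The event $R_e$ does not depend on $\omega_e$, and off this event neither does $f$. Hence $\E[fg]=\sum a_e^2$. The terms of $g$ are orthogonal, because for two distinct edges, the variable $\chi$ of one of them is independent of all the other factors. Since $G$ and $g$ are independent,
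$$
\sum a_e^2\le \P(G)\,\E|g|\le \P(G)\Big(\max_e\P(R_e)\sum a_e^2\Big)^{1/2},
$$
which is the claim.
\qed

We will take for $R_e$ the existence of a long open path starting or ending at $e$. Decorrelation is thus reduced to showing that such paths remain unlikely after conditioning on $\G_u$, uniformly in their position. This is Proposition~\ref{P:arm}.

\subsection{Discussion and Outline}

Dynamical percolation was introduced by H\"aggstr\"om, Peres and Steif \cite{HPS97}, and noise sensitivity by Benjamini, Kalai and Schramm \cite{BKS99}. Exceptional times for critical planar percolation were found by Schramm and Steif \cite{SSt10} on the triangular lattice, using exact exponents, and by Garban, Pete and Schramm \cite{GPS10} on the square lattice, using four-arm estimates. Tassion and Vanneuville \cite{TV23} gave another proof based on four-arm estimates. Schramm and Smirnov \cite{SSm11} proved that the subsequential limits of unoriented percolation are black noises. For oriented percolation, Schertzer and Sun \cite{ScS19} studied perturbations of the supercritical model and conjectured that its dynamical version converges to the dynamical Brownian web. At criticality the closest results are the box-crossing property and its consequences \cite{DTT18,Sa18}. To our knowledge, none of our three theorems was known.

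The oriented model is not its own planar dual, and none of its critical exponents is known. The usual exploration of the cluster has revealment of order $\pi(n)$, for which the Schramm--Steif inequality gives sensitivity to noise larger than $\pi(n)^{1/2}$. Exceptional times require sensitivity to noise smaller than $\pi(n)$. We reach noise of order $\pi(n)^2$.

Several ingredients are borrowed. Proposition~\ref{P:crit}~(ii) is a conditional and localized form of the level-one revealment inequality \cite{SSt10,OS07}. A quenched use of revealment appears in \cite{AGMT16}, and differential inequalities in the noise parameter appear in \cite{TV23}. The observation that one more site at the tip advances the right edge by at least two in expectation is Durrett's \cite{D84}. Section~\ref{S:basic} collects variants of arguments from \cite{DTT18,Sa18}. Lemma~\ref{L:assoc} is of the type proved in \cite{BHK06,AG16}, and we follow the Markov chain method of \cite{BHK06}. Proposition~\ref{P:width} is a critical counterpart of bounds on the supercritical edge speed in terms of the percolation probability; see \cite{DT89} for scaling inequalities of this kind. We prove the version that we need and claim no priority for the exponent inequality that it expresses. The new core of the paper is the cutting argument of Section~\ref{S:cut} and its combination with Proposition~\ref{P:crit}.

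We do not settle the question of \cite{SS13} in full. We do not prove that the limit in Theorem~\ref{T:black} is unique, and we do not treat near-critical limits. Nor do we expect the bound $1/2$ to be sharp. By analogy with \cite{GPS10}, the dimension should be $1-\beta$, where $\beta\approx0.276$ is the exponent of the percolation probability \cite{J99}.

Section~\ref{S:basic} derives basic estimates from Theorem~\ref{T:box}, and Section~\ref{S:width} proves that $w_n\le Cn\pi(n)^2$. Section~\ref{S:cut} bounds conditional arm probabilities. Theorems~\ref{T:exc} and \ref{T:dec} are proved in Section~\ref{S:dec}. Theorem~\ref{T:black} is proved in Section~\ref{S:limit}, which relies only on Section~\ref{S:basic}.

\section{Crossings and Arms}\label{S:basic}

The positive constants $c,C,\kappa$ may change from line to line. We omit integer parts and parity adjustments of the corners of boxes, which affect only constants. Two lattice paths that exchange their order share a site, so they can be spliced there. In particular, the pointwise maximum and minimum of two open paths are open. \emph{Time reversal} means reflecting in a horizontal line and reversing all arrows. It preserves the law of $(U,\omega)$. We use the Harris and BK inequalities freely.

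\subsection{Regularity of the width}

Say that $z=(x,k)$ \emph{splits until} time $m\ge k$ if $r_{(x,k)}(m)>r_{(x-2,k)}(m)$. In that case $z\to(r_z(m),m)$. If the two edges agree at some time, then by splicing the two half-lines reach the same sites at that time, and the edges agree forever. So a site that splits until $m$ also splits until all earlier times. Let $q(m)$ be the probability that $o$ splits until $m$.

\begin{lemma}\label{L:reg}{\bf [Consequences of box crossings]}
\begin{enumerate}
\item $H(kw_n,3n)+\P(|r_o(n)|\ge kw_n)\le Ce^{-ck}$.
\item For $m\le n$, we have $c(n/m)^{\kappa}\le w_n/w_m\le C(n/m)^{1-\kappa}$.
\item For each $K$ there is $c_K>0$ such that, for large $n$, every box with width in $[w_n/K,Kw_n]$ and height in $[n/K,Kn]$ is crossed in any given direction with probability in $[c_K,1-c_K]$.
\item $q(m)\le C/w_m$.
\end{enumerate}
\end{lemma}
{\bf Proof.} (i) A horizontal crossing of width $kw_n$ crosses $k$ edge-disjoint strips of width $w_n$. If $r_o(n)<-kw_n$, then none of the $k$ such strips in $[-kw_n,0]$ is crossed vertically. Both bounds follow from Theorem~\ref{T:box}.

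(ii) For $m\le3n$ we have $c\le H(w_m,3n)$, so $w_m\le Cw_n$ by (i). Next, $V(3w_m,km)\le Ce^{-ck}$, whereas $V(w_n,n)\ge c$. Hence $w_n>3w_m$ once $n/m$ exceeds a constant. These two facts give the lower bound.

For the upper bound, write $w=w_n$. Call an interval $[a,a']$ \emph{sealed} in a time slab of height $n$ if $[a-w,a'+w]$ is not crossed vertically, and neither $[a-w,a]$ nor $[a',a'+w]$ is crossed horizontally. Then no open path through the whole slab starts or ends in $[a,a']$. A vertical crossing of a wide box either stays in one of the boxes of width $3w$ placed on the grid $w\Z$, or crosses a strip of width $w$ horizontally. By Harris' inequality, an interval of length at most $Kw$ is therefore sealed with probability at least $c_K$.

Let $\mu_n:=\E[r_o(n)]$. Then $\mu_n\le Cw_n$ by (i), and $\mu_n\ge0$ because the edge speed $\inf_n\mu_n/n$ is zero at $p_c$ \cite{D84}. Restart the edge at time $n$ from the full half-line, and let $\tilde r:=r_{(r_o(n),n)}(2n)$. Then $\tilde r\ge r_o(2n)$ and $\E[\tilde r]=2\mu_n$. Consider the following six events, which involve disjoint sets of edges.
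\begin{itemize}
\item In the slab $[0,n]$: the interval $[-8w,-2w]$ is sealed, $[-w,0]$ is crossed vertically, and $[0,w]$ is not crossed horizontally.
\item In the slab $[n,2n]$: the interval $[-2w,w]$ is sealed, $[-6w,-5w]$ is crossed vertically, and $[-8w,-7w]$ is not crossed horizontally.
\end{itemize}
With probability at least $c$ they all occur. Then $r_o(n)\ge-w$, and the sites reached at time $n$ lie in $(-\infty,-8w)\cup(-2w,w)$. Hence $r_o(2n)<-7w$ and $\tilde r\ge-6w$. It follows that $\mu_{2n}\le2\mu_n-cw_n$ for large $n$. Thus $\mu_n\asymp w_n$ and $\mu_{2n}\le(2-c)\mu_n$, and iteration gives the upper bound.

(iii) Take $m=n/K'$ with $K'$ large in terms of $K$. Vertical crossings of $w_m\times3m$ boxes can be stacked and joined by horizontal crossings, which gives the lower bound for vertical crossings. A staircase of $k$ horizontal crossings of $3w_m\times m$ boxes, joined by vertical crossings, has width at least $kw_m$ and height at most $Ckm$. For $k=K'/(CK)$ we have $kw_m\ge Kw_n$ by (ii), which gives the lower bound for horizontal crossings. Finally, any crossing of the given box contains a vertical crossing of one of boundedly many $3w_m\times m$ boxes, or a horizontal crossing of one of boundedly many $w_m\times3m$ boxes. Harris' inequality gives the upper bounds.

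(iv) If two sites $z,z'$ at time $0$ both split until $m$, then open paths from them to $r_z(m)$ and $r_{z'}(m)$ are disjoint. The interval $[0,w_m]$ is sealed with probability at least $c$. By the BK inequality, it contains $k$ or more splitting sites with probability at most $(1-c)^k$. The expected number of such sites is therefore bounded.
\qed

\subsection{Arm events}

Fix large powers of two $n_0$ and $b\ge4$, and put
$$
n_j:=n_0b^j,\qquad v_j:=w_{n_j},\qquad B_j:=[-v_j,v_j]\times[0,n_j].
$$
By Lemma~\ref{L:reg}~(ii) we may assume that $v_{j+1}\ge10v_j$. Let $\partial B_j$ consist of the top and the two lateral sides of $B_j$. Put $A(N):=\{o\to\partial B_N\}$. For $i<N$ put $A(i,N):=\{B_i\to\partial B_N\}$, an event which depends only on the edges of $B_N$ that are not in $B_i$. For $i\ge N$, let $A(i,N)$ be the sure event.

\begin{lemma}\label{L:qm}{\bf [Quasi-multiplicativity]}
For $i\le N$,
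$$
\P(A(N))\asymp\pi(n_N),\qquad \P(A(i,N))\asymp\frac{\pi(n_N)}{\pi(n_i)},\qquad \P(A(i,N))\le C\Big(\frac{n_i}{n_N}\Big)^{\kappa}.
$$
Moreover $\pi(n_{j+1})\asymp\pi(n_j)$.
\end{lemma}
{\bf Proof.} Let $i<N$. If the two strips $\pm[v_N/2,v_N]\times[0,n_N]$ are crossed vertically, then any open path from $B_i$ to $\partial B_N$ can be continued to time $n_N$. By Harris' inequality, $\P(A(i,N))\le C\P(B_i\to\Z\times\{n_N\})$, and in the same way $\P(A(N))\le C\pi(n_N)$. This proves the first claim. Since $\pi(n_N)\le\P(A(i))\P(A(i,N))$, it also gives the lower bound in the second.

For the upper bound put $m=n_i$, $w=v_i$ and $I=[-w,w]\times\{2m\}$. By Lemma~\ref{L:reg}~(i), the sites reached from $B_i$ at time $2m$ are covered by a number of translates of $I$ with bounded mean. Hence $\P(A(i,N))\le C\P(I\to\Z\times\{n_N\})$.

Suppose now that both strips $\pm[w,2w]\times[0,3m]$ are crossed vertically, and that $[-2w,2w]\times[km,(k+1)m]$ is crossed in both horizontal directions for $k=0,1,2$. If $o$ reaches time $m$, then it reaches one of the two vertical crossings by time $m$, and both by time $2m$. Any open path from $I$ to time $3m$ meets one of them, or meets a horizontal crossing which comes from one of them. So Harris' inequality gives $\pi(n_N)\ge c\,\pi(m)\P(I\to\Z\times\{n_N\})$, as required.

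By Lemma~\ref{L:reg}~(iii) and Harris' inequality, $c\le\P(A(j,j+1))\le1-c$. These events are independent, and the last two claims follow.
\qed

\section{Width and Survival Probability}\label{S:width}

\begin{proposition}\label{P:width}{\bf [Width bound]}
For all $n\ge1$, we have $w_n\le C\,n\,\pi(n)^2$.
\end{proposition}

It suffices to treat $n=n_j$. Write $w=w_n$. In this section we work in the strip $[-1,3w]\times\Z$, and we declare all edges between the vertical lines at $-1$ and $0$ to be open. Then there is a rightmost bi-infinite open path $\gamma$ in the strip. Its law is invariant under even time shifts and under $k\mapsto-k$. For even $x\in[w,2w]$, let $O_x$ be the event that $(x,0)$ lies on a bi-infinite open path in the strip, and put
$$
F_x^{\pm}:=\{\gamma(\pm k)<x\ \mbox{ for all } 1\le k\le n\}.
$$

\begin{lemma}\label{L:assoc}{\bf [Conditional association]}
$\P(F_x^-\cap F_x^+\,|\,O_x)\ge\P(F_x^-\,|\,O_x)\,\P(F_x^+\,|\,O_x)$.
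\end{lemma}
{\bf Proof.} Replace bi-infinite paths by paths from time $-N$ to time $N$. As $N\to\infty$, the corresponding event and rightmost path decrease to $O_x$ and $\gamma$. So it suffices to treat finite $N$.

Let ${\cal P}$ be the set of lattice paths in the strip through $(x,0)$, ordered from left to right. For $\lambda\in{\cal P}$ and a configuration $\omega$, open the edges of $\lambda$ in $\omega$. In the resulting configuration, let $\Phi(\lambda,\omega)$ and $\Psi(\lambda,\omega)$ be the rightmost and the leftmost open path in ${\cal P}$, and let $\Gamma(\lambda,\omega)$ be the rightmost open path overall. Taking maxima and minima of paths shows that all three are increasing in $\lambda$. Also $\Phi$ and $\Gamma$ are increasing in $\omega$, while $\Psi$ is decreasing in $\omega$.

Condition on $O_x$. Given the leftmost open path in ${\cal P}$, the edges to its right have their original law. The symmetric statement holds for the rightmost one. Hence, for independent configurations $\omega_k,\omega'_k$, the law of the leftmost path is stationary for the Markov chain
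$$
\lambda_{k+1}:=\Psi\big(\Phi(\lambda_k,\omega_k),\omega'_k\big).
$$
From every state, this finite chain jumps to the leftmost element of ${\cal P}$ with positive probability, so it converges to its stationary law. Start it from a fixed path. Then the law of $\Gamma(\lambda_k,\omega_k)$ converges to the conditional law of $\gamma$. The path $\Gamma(\lambda_k,\omega_k)$ is increasing in the $\omega_i$ and decreasing in the $\omega'_i$. Both $F_x^-$ and $F_x^+$ are decreasing events of the path, so the claim follows from Harris' inequality.
\qed

\noindent
{\bf Proof of Proposition~\ref{P:width}.} Observe that $O_x\cap F_x^\pm=\{\gamma(0)=x\}\cap F_x^\pm$. We use three estimates.

First, on $O_x$ the site $(x,0)$ has a forward and a backward open path, each of which lasts for time $n$ or travels a distance $w$ before using a modified edge. Thus $\P(O_x)\le C\pi(n)^2$ by Lemma~\ref{L:qm}.

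Second, two times at which $\gamma$ is strictly larger than at all other times within distance $n$ are more than $n$ apart. By stationarity,
$$
\sum_x\P(O_x\cap F_x^-\cap F_x^+)\le 2/n.
$$

Third, suppose that $[0,3w]\times[-n,0]$ is not crossed vertically and that $[0,w]\times[-n,n]$ is not crossed from left to right. Then $\gamma<w$ on $[0,n]$. Suppose also that $[0,3w]\times[n,2n]$ is crossed from left to right, $[2w,3w]\times[n,3n]$ vertically, and $[0,3w]\times[2n,3n]$ from right to left. Then $\gamma$ reaches $2w$ by time $3n$. The two groups of events are independent, and each has probability at least $c$. When both occur, a time shift of $O_x\cap F_x^-$ occurs at the first visit of $\gamma$ to $x$ after time $n$. A union bound gives $\P(O_x\cap F_x^-)\ge c/n$. The same bound holds for $F_x^+$ by time reversal.

Combining these estimates with Lemma~\ref{L:assoc} yields
$$
\frac2n\ \ge\ \sum_x\frac{\P(O_x\cap F_x^-)\,\P(O_x\cap F_x^+)}{\P(O_x)}\ \ge\ \frac{c\,w}{n^2\pi(n)^2},
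$$
which is the claim.
\qed

\section{Cutting the Right Edge}\label{S:cut}

In this section we show that long open paths remain unlikely given $\G_u$. The idea is to modify $\omega$ by closing a few edges of $W_u$, so that the right edge moves far to the left. The modification leaves $\G_u$ unchanged, and it changes the law of the configuration by a controlled density.

\subsection{A single cut}

Fix $L\ge1$. By Lemma~\ref{L:reg}~(ii) and (iv), $\sum_{m=0}^Lq(m)\le CL/w_L$. We can therefore fix $c_0>0$, independent of $L$, such that
\begin{equation}\label{uL}
u_L:=c_0\frac{w_L}{L}\qquad\mbox{satisfies}\qquad u_L\sum_{m=0}^Lq(m)\le\frac12 .
\end{equation}

Let $A\subset2\Z$ be infinite and bounded above, and let $r(k)=r(k;\omega)$ be the rightmost site at time $k$ that is reached from $A\times\{0\}$. For $1\le k\le L$, let $e_k$ be the edge from $(r(k-1),k-1)$ to $z_k:=(r(k-1)+1,k)$. Call $k$ a \emph{candidate} if $e_k\in W_{u_L}$ and $z_k$ splits until time $L$. Whether $k$ is a candidate does not depend on the state of $e_k$.

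Let $D$ be the number of candidates. Define $\tilde\omega$ by closing $e_k$ for the first candidate $k$, and put $\tilde\omega:=\omega$ if there is none. Both $D$ and the choice of the edge depend only on the variables in the slab $[0,L]$.

\begin{lemma}\label{L:cut}{\bf [Cost and effect of one cut]}
Uniformly in $A$ and $L$, the following hold.
\begin{enumerate}
\item The law of $(U,\tilde\omega)$ has density at most $1+\frac{p}{1-p}D$ with respect to the law of $(U,\omega)$, and $\E[D^2]\le1$.
\item For every $n\ge L$, we have $\E[r(n;\omega)-r(n;\tilde\omega)]\ge p\,c_0w_L$.
\end{enumerate}
\end{lemma}
{\bf Proof.} Write $u=u_L$. Let $D_k$ be the number of $j<k$ such that $e_j\in W_u$ and $z_j$ splits until time $k-1$. It is determined by the variables before time $k-1$, and it is at least the number of candidates smaller than $k$. Given the variables before time $j-1$, the label of $e_j$ and the edges after time $j$ have their original law. So (\ref{uL}) gives
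$$
\E[D]\le\tfrac12,\qquad \E[D_k]=u\sum_{j<k}q(k-1-j)\le\tfrac12,\qquad
\E[D^2]\le\E[D]+2\sum_{k}\E[D_k]\,u\,q(L-k)\le1 .
$$
For $\phi\ge0$, changing the state of $e_k$ from open to closed gives
$$
\E[\phi(U,\tilde\omega)]\le\E[\phi(U,\omega)]+\frac p{1-p}\sum_k\E\big[\phi(U,\omega);\ k\mbox{ is a candidate},\ e_k\mbox{ is closed}\big].
$$
This proves (i).

For (ii), put
$$
J_k:=r_{z_k}(n)-r_{z_k-(2,0)}(n)\ge0,\qquad E_k:=\{D_k=0,\ e_k\in W_u,\ e_k\mbox{ is open}\}.
$$
Suppose that $E_k$ occurs and $J_k>0$. Then $k$ is the first candidate. In $\omega$, the site $z_k$ is reached and splits until $n$, so $r(n;\omega)\ge r_{z_k}(n)$. In $\tilde\omega$, every site reached at time $k$ lies strictly to the left of $z_k$, so $r(n;\tilde\omega)\le r_{z_k-(2,0)}(n)$. Since at most one $k$ is the first candidate,
$$
r(n;\omega)-r(n;\tilde\omega)\ge\sum_{k=1}^L1_{E_k}J_k .
$$
The event $E_k$ and the site $z_k$ are determined by the variables before time $k$. Given these variables, $J_k$ has mean $2$ by translation invariance. Finally $\P(E_k)\ge pu/2$, so the sum has mean at least $puL=pc_0w_L$.
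\qed

\subsection{Conditional arm probabilities}

Repeating the cut in $K$ consecutive slabs gains a distance of order $Kw_L$. This exceeds the natural scale $w_{KL}$, because the width grows sublinearly.

\begin{proposition}\label{P:retreat}{\bf [Conditional retreat]}
For all $\Lambda,\eps>0$ there are $K,\eta>0$ such that, if $n$ is a large power of two and $Kw_n/n\le u\le1$, then
$$
\P\Big(\P\big(r_o(n)<-\Lambda w_n\,\big|\,\G_u\big)<\eta\Big)\le\eps .
$$
\end{proposition}
{\bf Proof.} Let $M_1,M_2$ be powers of two, to be chosen, and write $m=M_1L$ and $n=M_2m$.

Start from $(-\infty,0]\times\{0\}$, and perform a cut in each of the $M_1$ slabs of height $L$ that make up $[0,m]$, from the bottom up. In each slab, take for $A$ the set reached at its bottom in the configuration modified so far. This set is independent of the variables in the slab and above it, which are still untouched. So Lemma~\ref{L:cut} applies at each step. If $X$ is the position of the edge at time $m$ after all these cuts, then by Lemma~\ref{L:reg}~(i) and (ii),
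$$
\E[X]\le Cw_m-pc_0M_1w_L\le-w_m
$$
once $M_1$ is a sufficiently large constant. By Lemma~\ref{L:cut}~(i), applied conditionally slab by slab, the modified law has a density of $L^2$ norm at most $C^{M_1}$. The Cauchy--Schwarz inequality and Lemma~\ref{L:reg}~(i) then give $\E[X^2]\le Cw_m^2$.

Run $M_2$ such stages in succession, each time restarting from the full half-line that ends at the current position. Call the final configuration $\tilde\omega$. By monotonicity, $r_o(n;\tilde\omega)$ is at most a sum of $M_2$ independent copies of $X$. By Chebyshev's inequality, it is at most $-M_2w_m/2$ with probability at least $1-C/M_2$. Lemma~\ref{L:reg}~(ii) allows us to choose $M_2$ so large that $M_2w_m/2>\Lambda w_n$ and $C/M_2\le\eps/2$. Writing $B:=\{r_o(n)<-\Lambda w_n\}$, we obtain $\P(\tilde\omega\in B)\ge1-\eps/2$.

Choose $K$ so that $Kw_n/n\ge u_L$. Only edges of $W_u$ have been changed, so $h:=\P(B\,|\,\G_u)$ takes the same value at $(U,\omega)$ and at $(U,\tilde\omega)$. The event $B\cap\{h<\eta\}$ has probability at most $\eta$ under the original law. The law of $(U,\tilde\omega)$ has a density of $L^2$ norm at most $C^{M_1M_2}$. Therefore
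$$
\P(h<\eta)\le\P(\tilde\omega\notin B)+C^{M_1M_2}\sqrt\eta\le\eps
$$
for $\eta$ small enough.
\qed

The scale at which noise $u$ takes effect is $\ell(u):=\min\{n\ge1:w_n/n\le u\}$. From Lemma~\ref{L:reg}~(ii) we get $w_{\ell(u)}/\ell(u)\ge cu$, and
\begin{equation}\label{ell}
\ell(u')\le C\frac{u}{u'}\,\ell(u)\quad(u\le u'\le1),\qquad\mbox{so that}\qquad \int_u^1\ell(u')^\kappa\,\frac{du'}{u'}\le C\ell(u)^\kappa .
\end{equation}
Let $\Arm^+_j(z)$ be the event $\{z\to z+\partial B_j\}$, and let $\Arm^-_j(z)$ be the event $\{z-\partial B_j\to z\}$.

\begin{proposition}\label{P:arm}{\bf [Conditional arm bound]}
There is $\kappa>0$ such that, for every box ${\cal D}$ of width at most $Kv_j$ and height at most $Kn_j$, and all $0<u\le1$,
$$
\E\Big[\max_{z\in{\cal D}}\ \P\big(\Arm^\pm_j(z)\,\big|\,\G_u\big)\Big]\le C_K\Big(\frac{\ell(u)}{n_j}\Big)^{\kappa}.
$$
\end{proposition}
{\bf Proof.} By time reversal it suffices to treat forward arms. Fix $\eps$ with $2\sqrt\eps\le b^{-3}$. For a large $\Lambda$, put
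$$
S_i':=[-\tfrac12\Lambda v_i,\tfrac12\Lambda v_i]\times[0,n_i],\qquad S_i:=[-\Lambda v_i,\Lambda v_i]\times[0,2n_i],
$$
so that $S_i'\subset S_i\subset S'_{i+1}$. Let $\Delta_i$ be the intersection of two decreasing events:
\begin{itemize}
\item $[-\Lambda v_i,\Lambda v_i]\times[n_i,2n_i]$ is not crossed vertically;
\item neither of the strips $\pm[\frac12\Lambda v_i,\Lambda v_i]\times[0,2n_i]$ is crossed horizontally.
\end{itemize}
On $\Delta_i$, no open path from $S_i'$ reaches the top or the sides of $S_i$. The events $\Delta_i$ depend on disjoint sets of edges.

By Lemma~\ref{L:reg}~(i) and Markov's inequality, we can fix $\Lambda$ so that the second event has conditional probability at least $1/2$ given $\G_u$, except with probability $\eps/2$. The first event holds if the right edge started from $(\Lambda v_i,n_i)$ is to the left of $-\Lambda v_i$ at time $2n_i$. So Proposition~\ref{P:retreat} applies to it whenever $n_i\ge K'\ell(u)$, for a suitable constant $K'$. Harris' inequality holds conditionally on $\G_u$. Hence there is $\eta>0$ such that every such scale $i$ is \emph{good}, in the sense that $\P(\Delta_i\,|\,\G_u)\ge\eta$, with probability at least $1-\eps$. Different scales are good independently.

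Let $i_0$ be the first index with $n_{i_0}\ge K'\ell(u)$. Let $k$ be the number of $i\ge i_0$ for which $S_i$ has less than half the width and height of $B_j$. Then $|k-\log_b(n_j/\ell(u))|\le C$, unless $n_j\le C\ell(u)$, in which case there is nothing to prove. Fewer than $k/2$ of these scales are good with probability at most $2^k\eps^{k/2}\le b^{-3k}$. Otherwise,
$$
\P(\Arm^+_j(z)\,|\,\G_u)\le(1-\eta)^{k/2}\qquad\mbox{for all } z\in S'_{i_0}.
$$
The box ${\cal D}$ is covered by $C_Kb^{2k}$ translates of $S'_{i_0}$. The expectation in the statement is therefore at most $(1-\eta)^{k/2}+C_Kb^{-k}$.
\qed

\section{Decorrelation and Exceptional Times}\label{S:dec}

We now verify the hypotheses of Proposition~\ref{P:crit}. Let $e^-$ and $e^+$ be the initial and final sites of an edge $e$. Throughout, $u=1-e^{-\tau}\asymp\tau$.

\bigskip\noindent
{\bf Proof of Theorem~\ref{T:dec}~(i).} We may assume that $u\ge w_n/n$. Choose $j$ with $n_j\ge c_Kn$ such that $B_j$ has less than a quarter of the width and height of the given box. Divide the box into the half where the crossing starts and the half where it ends. If $e$ is pivotal and lies in the first half, then $\Arm^+_j(e^+)$ occurs. If it lies in the second half, then $\Arm^-_j(e^-)$ occurs.

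Apply Proposition~\ref{P:crit} to each half, with $G$ the sure event. By Proposition~\ref{P:arm}, we get $-u'Q_f'(u')\le C_K(\ell(u')/n)^\kappa$ for all $u'$. By (\ref{ell}),
$$
Q_f(u)-Q_f(1)\le C_K\Big(\frac{\ell(u)}n\Big)^\kappa\le C_K\Big(\frac{w_n}{nu}\Big)^{\kappa},
$$
where the last step uses (\ref{ell}) again, together with $\ell(w_n/n)\le n$.
\qed

\noindent
{\bf Proof of Theorem~\ref{T:dec}~(ii).} Put $\Theta_{i,N}(u):=Q_{A(i,N)}(u)/\P(A(i,N))^2$. This function is nonincreasing and equals $1$ at $u=1$. It is identically $1$ if $N\le i$. We claim that there are constants $K$ and $C_0$ such that
\begin{equation}\label{Theta}
\Theta_{i,N}(u)\le C_0\qquad\mbox{whenever } i\ge1\mbox{ and } n_i\ge K\ell(u).
\end{equation}
Choose $C_0\ge2$ so that the bound holds for $N=i+1$, which is possible because $\P(A(i,i+1))\ge c$.

Let $N\ge i+2$ and $f=1_{A(i,N)}$. For $i\le j<N$, let ${\cal E}_j$ be the set of edges of $B_{j+1}$ that are not in $B_j$. For $e\in{\cal E}_j$, put
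$$
R_e:=\Arm^+_{j-1}(e^+)\ \mbox{ if } j\le N-2,\qquad R_e:=\Arm^-_{j-1}(e^-)\ \mbox{ if } j=N-1 .
$$
A pivotal edge has an open path from $B_i$ to $e^-$ and an open path from $e^+$ to $\partial B_N$, so $R_e$ occurs. The events $R_e$ involve no edge of $B_{j-1}$, and for $j\le N-2$ they involve only edges of $B_{j+2}$. Proposition~\ref{P:crit}~(ii) therefore applies with
$$
G:=A(i,j-1)\cap A(j+2,N).
$$
The conditional probabilities of $A(i,j-1)$, of $A(j+2,N)$ and of the family $(R_e)$ depend on three disjoint sets of edges, and so they are independent. Taking expectations and using Proposition~\ref{P:arm}, we find
$$
-uQ_f'(u)\le C\sum_{j=i}^{N-1}\Big(\frac{\ell(u)}{n_j}\Big)^\kappa\,Q_{A(i,j-1)}(u)\,Q_{A(j+2,N)}(u)\qquad\mbox{for all } 0<u\le1 .
$$
Lemma~\ref{L:qm} gives $\P(A(i,j-1))\P(A(j+2,N))\le C\P(A(i,N))$. Divide by $\P(A(i,N))^2$ and integrate, using (\ref{ell}) and the monotonicity of $\Theta$:
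$$
\Theta_{i,N}(u)\le1+C\sum_{j=i}^{N-1}\Big(\frac{\ell(u)}{n_j}\Big)^\kappa\,\Theta_{i,j-1}(u)\,\Theta_{j+2,N}(u).
$$
By induction on $N-i$, the right side is at most $1+CC_0^2K^{-\kappa}$. This is at most $C_0$ if $K$ is large, which proves (\ref{Theta}).

Now let $n_N\le n<n_{N+1}$, and let $i\ge1$ be the first index with $n_i\ge K\ell(u)$. If $N>i$, then by independence, (\ref{Theta}) and Lemma~\ref{L:qm},
$$
\P\big(A(N)\mbox{ occurs in }\omega^0\mbox{ and }\omega^\tau\big)\le\P(A(i))\,Q_{A(i,N)}(u)\le C\,\frac{\pi(n)^2}{\pi(n_i)} .
$$
If $N\le i$, the same bound holds, because the left side is at most $C\pi(n)$ and $\pi(n_i)\le C\pi(n)$. Finally $n_i\asymp\ell(u)$, so Proposition~\ref{P:width} gives $\pi(n_i)^2\ge cw_{n_i}/n_i\ge cu$.
\qed

\noindent
{\bf Proof of Theorem~\ref{T:exc}.} We use the standard second moment argument \cite{HPS97,SSt10}. Let $\Ti_n$ be the set of $\tau\in[0,1]$ such that $o\to\Z\times\{n\}$ in $\omega^\tau$, and put $\nu_n(d\tau):=1_{\Ti_n}(\tau)\,d\tau/\pi(n)$. The total mass of $\nu_n$ has mean $1$. For $0\le a<1/2$, Theorem~\ref{T:dec}~(ii) gives
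$$
\E\iint\frac{\nu_n(d\tau)\,\nu_n(d\tau')}{|\tau-\tau'|^a}\le C\int_0^1\!\!\int_0^1\frac{d\tau\,d\tau'}{|\tau-\tau'|^{a+1/2}}=:C_a<\infty .
$$
Fix $a\in(0,1/2)$. By the Paley--Zygmund and Markov inequalities, with probability bounded below uniformly in $n$, the measure $\nu_n$ has mass at least $1/2$ and $a$-energy at most a constant. With positive probability this happens for infinitely many $n$. A weak limit along such $n$ is a nonzero measure of finite $a$-energy carried by $\bigcap_n\overline{\Ti_n}$. This set differs from $\bigcap_n\Ti_n\subset\Ti$ only by resampling times, which are countable. By Frostman's criterion, $\Ti\cap[0,1]$ has dimension at least $a$ with positive probability. The dynamics is a product of mixing chains and so is ergodic. Hence $\Ti$ has dimension at least $a$ almost surely. Now let $a\uparrow1/2$.

For the upper bound, divide $[0,1]$ into $n^2$ equal intervals. The edges that are open at some moment of one interval are dominated by percolation with parameter $p+n^{-2}$. Survival to time $n$ depends on at most $2n^2$ edges. So the interval meets $\Ti_n$ with probability at most
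$$
\big(1+p^{-1}n^{-2}\big)^{2n^2}\pi(n)\le Cn^{-\kappa},
$$
by Lemma~\ref{L:qm}. Thus $\bigcap_n\Ti_n$ has dimension at most $1-\kappa/2$. The set $\Ti$ is a countable union of sets with the same law up to translation.
\qed

\section{Scaling Limits}\label{S:limit}

For compact intervals $I,J$ with nonempty interior, let $Y^n(s,I;t,J)$ be the indicator that $\Ri^n_{s,t}$ meets $I\times J$. We use two consequences of Section~\ref{S:basic}. First, for fixed $t>0$,
\begin{equation}\label{thin}
\lim_{\theta\downarrow0}\ \limsup_{n\to\infty}\ \P\big([0,\theta w_n]\times\{0\}\to\Z\times\{\lfloor tn\rfloor\}\big)=0
\end{equation}
by Lemma~\ref{L:qm}. Second, by Lemma~\ref{L:reg}~(i) and (ii), for $0<\delta\le1$,
\begin{equation}\label{slow}
H(\theta w_n,\delta n)\le C\exp(-c\,\theta\,\delta^{-\kappa}).
\end{equation}

\subsection{The flow property}

The main point is that a forward cluster and a backward cluster which come close to each other do in fact meet.

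\begin{lemma}\label{L:glue}{\bf [Continuity and gluing]}
Fix $s<t<t'$ and intervals $I,J$.
\begin{enumerate}
\item As $(\bar s,\bar I,\bar t,\bar J)\to(s,I,t,J)$, we have
$$
\limsup_{n}\P\big(Y^n(\bar s,\bar I;\bar t,\bar J)\ne Y^n(s,I;t,J)\big)\to0 .
$$
\item Let $\xi$ be the set of sites at time $k:=\lfloor tn\rfloor$ that are reached from $w_nI\times\{\lfloor sn\rfloor\}$. Let $\hat\xi$ be the set of sites at time $k$ that lead to $w_nJ\times\{\lfloor t'n\rfloor\}$. Then
$$
\lim_{\delta\downarrow0}\ \limsup_{n}\ \P\big({\rm dist}(\xi,\hat\xi)\le\delta w_n,\ \xi\cap\hat\xi=\emptyset\big)=0 .
$$
\end{enumerate}
\end{lemma}
{\bf Proof.} We begin with (ii). Fix $0<\theta<\min(t-s,t'-t)$. Let $j_0$ be the first index with $v_{j_0}\ge4\delta w_n$ and $n_{j_0}\ge2\delta n$, and let $j_1$ be the last index with $n_{j_1}\le\theta n$. Then $h:=j_1-j_0\to\infty$ as $\delta\downarrow0$, uniformly in large $n$. By Lemma~\ref{L:reg}~(i), we may assume that $\xi\subset[-Kw_n,Kw_n]$ for a large constant $K$. Place a grid of spacing $v_{j_0}/2$ in this interval. It has at most $C_{K,\theta}\,b^h$ points.

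For a grid point $x$, call a scale $j\in(j_0,j_1]$ \emph{regular} if
$$
[x+\tfrac12\Lambda v_j,\ x+\Lambda v_j]\times[k-n_j,k+n_j]
$$
is not crossed horizontally. Different scales are regular independently, each with probability at least $1-Ce^{-c\Lambda}$. We fix $\Lambda$ so large that, except with probability $C_{K,\theta}\,b^{-h}$, every grid point has at least $h/2$ regular scales.

A \emph{hook} at $x$ and scale $j$ is the open path obtained by splicing
\begin{itemize}
\item a right-to-left crossing of $[x-2v_j,x+\Lambda v_j]\times[k-n_j,k-n_j/2]$,
\item a vertical crossing of $[x-2v_j,x-v_j]\times[k-n_j,k+n_j]$,
\item a left-to-right crossing of $[x-2v_j,x+\Lambda v_j]\times[k+n_j/2,k+n_j]$.
\end{itemize}
Hooks at different scales use disjoint edges. Each exists with probability at least $c_\Lambda>0$, by Lemma~\ref{L:reg}~(iii).

Suppose that ${\rm dist}(\xi,\hat\xi)\le\delta w_n$. Let $X$ be the largest integer such that both sets meet $[X-\delta w_n,X]$. Let $\gamma^-$ be the rightmost open path from $w_nI\times\{\lfloor sn\rfloor\}$ to $(-\infty,X]\times\{k\}$. Let $\gamma^+$ be the rightmost open path from $(-\infty,X]\times\{k\}$ to $w_nJ\times\{\lfloor t'n\rfloor\}$. Taking maxima of paths shows that the event that $(X,\gamma^-,\gamma^+)$ takes a given value depends only on edges on or to the right of these paths. Conditionally on this triple, we may therefore assume that $\omega$ agrees, to the left of the two paths, with a fresh configuration $\omega'$.

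Choose a grid point $x$ within distance $v_{j_0}$ of both $\gamma^-(k)$ and $\gamma^+(k)$. Outside the exceptional event above, there are at least $h/2$ scales $j$ for which both paths stay to the left of $x+\Lambda v_j$ within time $n_j$ of $k$. This last property depends only on the triple. A hook of $\omega'$ at such a scale starts to the right of $\gamma^-$, passes to the left of both paths at time $k$, and ends to the right of $\gamma^+$. Its portion between its last meeting with $\gamma^-$ and its first meeting with $\gamma^+$ is open in $\omega$, and it forces $\xi\cap\hat\xi\ne\emptyset$. The conditional probability that there is no such hook is at most $(1-c_\Lambda)^{h/2}$. This proves (ii).

For (i), small changes of $I$ and $J$ are handled by (\ref{thin}) and its time reversal. By time reversal again, it remains to compare the final times $t$ and $\bar t\in(t,t+\delta]$, with estimates that are locally uniform in $t$. Let $J^\rho$ be the $\rho$-neighbourhood of $J$. A path that ends in $J$ at rescaled time $\bar t$ is in $J^\rho$ at time $t$, except on an event whose probability tends to $0$ with $\delta$, by (\ref{slow}).

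Conversely, suppose that $J$ is reached at time $t$, and let $\gamma^-$ be the rightmost path that realizes this. The edges to its left and all edges after time $k$ are fresh. The argument above, applied to $\gamma^-$ alone, shows that a hook is attached to it with probability tending to $1$ as $\delta\downarrow0$. At time $\lfloor\bar tn\rfloor$ the hook is within distance $3v_{j_1}\le C\theta^\kappa w_n$ of $w_nJ$. So $J^\rho$ is reached at time $\bar t$ if $\theta$ is small in terms of $\rho$. Letting $\rho\downarrow0$ and using (\ref{thin}) completes the proof.
\qed

\noindent
{\bf Proof of Theorem~\ref{T:black}, except blackness.} By compactness, $(\Ri^n_{s,t})$ converges jointly for rational $s<t$ along a subsequence. Lemma~\ref{L:glue}~(i) extends the convergence to all real times and gives continuity in probability. It also shows that the $Y^n$ converge jointly to the indicators $Y(s,I;t,J)$ that $\Ri_{s,t}$ meets $I\times J$. Independence and translation invariance pass to the limit. By Lemma~\ref{L:reg}~(i), the relations $\Ri_{s,t}$ and their inverses a.s.\ map bounded sets to bounded sets. Their compositions are therefore closed.

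For $\delta=2^{-m}$ and $J_i:=[i\delta,(i+1)\delta]$, put
$$
Z_\delta:=\max_{i\in\Z}\,Y(s,I;t,J_i)\,Y(t,J_i;t',J).
$$
Then $Z_\delta\ge Y(s,I;t',J)$, and Lemma~\ref{L:glue}~(ii) shows that $Z_\delta\to Y(s,I;t',J)$ in probability. On the other hand, $Z_\delta$ decreases to the indicator that the compact sets $\Ri_{s,t}(I)$ and $\Ri_{t,t'}^{-1}(J)$ intersect. This is the indicator that $\Ri_{s,t}\circ\Ri_{t,t'}$ meets $I\times J$. Two closed sets that meet the same rational rectangles are equal, which proves (i).

It follows that $(\F_{s,t})$ is a noise. It is nontrivial, since Lemma~\ref{L:reg}~(iii) gives $0<\E[Y(0,I;1,I)]<1$.
\qed

\subsection{Verification of blackness}

Let $g$ belong to the first chaos. Call $f$ \emph{elementary on $[s,t]$} if it is a finite product of variables $Y(s,I;t,J)$ with these fixed $s$ and $t$. By the flow property, products of elementary functions on consecutive intervals span a dense subspace of $L^2$. For such a product, independence gives
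$$
\E\Big[g\prod_if_i\Big]=\sum_i\E[gf_i]\prod_{j\ne i}\E[f_j].
$$
So it suffices to show that $\E[gf]=0$ for $f$ elementary on $[s,t]$.

Divide $[s,t]$ into $M$ equal intervals, with $M$ even, and let $\F_1,\dots,\F_M$ be their $\sigma$-fields. Put $P_Mf:=\sum_i(\E[f\,|\,\F_i]-\E f)$. The map $P_M$ is an orthogonal projection, and $|\E[gf]|\le\|g\|_2\|P_Mf\|_2$. Let $f^n$ be the lattice version of $f$, and let $P_M^n$ be the analogous projection, defined by conditioning on all edges of a slab. Testing against sums of cylinder functions of single slabs shows that $\|P_Mf\|_2\le\limsup_n\|P^n_Mf^n\|_2$. It remains to prove that
\begin{equation}\label{chaos}
\lim_{M\to\infty}\ \limsup_{n\to\infty}\ \|P_M^nf^n\|_2=0 .
\end{equation}

Fix $K$ large and $\theta$ small. Define $\tilde f$ like $f^n$, but allowing only paths that stay in $[-Kw_n,Kw_n]$ and whose horizontal range within each slab is at most $\theta w_n$. By Lemma~\ref{L:reg}~(i) and (\ref{slow}),
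$$
\P(\tilde f\ne f^n)\le Ce^{-cK}+CMK\theta^{-1}\exp(-c\,\theta M^\kappa),
$$
where the constants may depend on $f$.

Order the edges of each slab, and let $b_e$ be the conditional expectation of $\tilde f\chi_e$ given the edges that precede $e$ in its own slab. The martingale decomposition within each slab gives $P_M^n\tilde f=\sum_eb_e\chi_e$, so that $\|P_M^n\tilde f\|_2^2=\sum_e\E[b_e^2]$.

Let $e$ be in one of the upper $M/2$ slabs. Let $R_e$ be the event that an open path from time $\lfloor sn\rfloor$ reaches the bottom of that slab within horizontal distance $\theta w_n$ of $e^-$. This event occurs if $e$ is pivotal for $\tilde f$. It depends only on earlier slabs, and so it is independent of $b_e$ and $\chi_e$. By (\ref{thin}) and time reversal, $\P(R_e)\le\eps(\theta)$ for large $n$, where $\eps(\theta)\to0$ as $\theta\downarrow0$, uniformly in $M$. The variables $b_e\chi_e1_{R_e}$ are orthogonal. With sums over the upper slabs,
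$$
\sum_e\E[b_e^2]=\E\Big[\tilde f\sum_eb_e\chi_e1_{R_e}\Big]\le\Big(\eps(\theta)\sum_e\E[b_e^2]\Big)^{1/2}.
$$
Hence the upper slabs contribute at most $\eps(\theta)$. By time reversal, so do the lower slabs. Since $P_M^n$ is a contraction, letting $n\to\infty$, then $M\to\infty$, and finally $K\to\infty$ and $\theta\downarrow0$ gives (\ref{chaos}). This completes the proof of Theorem~\ref{T:black}.
\qed

\end{document}
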